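\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\NN}{\mathbf N}
\newcommand{\ff}{\mathbf f}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Conformally invariant limits of loop soup clusters]{Conformally invariant limits of loop soup clusters with every dimension between $2$ and $5/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

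\begin{abstract}
We study the critical loop soup on the metric graph of $\Z^d$ with long-range conductances of order $|x-y|^{-d-\sigma}$. For all $d/3<\sigma<\min(d,2)$, we prove that its clusters, viewed as measures, have a scaling limit. The limit depends only on $d$ and $\sigma$ and is invariant under all M\"obius maps. Its measures have dimension $(d+\sigma)/2$, and their sum with random signs is the fractional Gaussian field. In $\R^3$ this gives a one-parameter family of conformally invariant percolation limits, whose dimensions fill the interval $(2,5/2)$. The proof rests on an exact identity, valid on every finite network, for the change in multi-terminal connection probabilities under a star--mesh transformation.
\end{abstract}

\maketitle

\section{Introduction}

In the plane, conformally invariant scaling limits of critical clusters come in one-parameter families. This paper constructs such a family in three dimensions, as the scaling limits of lattice percolation models. The models are loop soups on metric graphs with long edges.

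We first describe the clusters on a finite graph. A \emph{network} is a finite set $V$ together with a symmetric positive definite matrix $L$ whose off-diagonal entries $-J(x,y)$ are nonpositive. Its Green's function is $G=L^{-1}$. We identify functions and measures on $V$, and write $\la f,g\ra=\sum_xf(x)g(x)$ and $G(f,g)=\la f,Gg\ra$. Let $\phi$ be the Gaussian free field (GFF), that is, the centered Gaussian vector with covariance $G$, and put $s_x=|\phi_x|$. Given $\phi$, open each edge $xy$ independently with probability
\begin{equation}\label{eq:rule}
1-\exp\big(-2J(x,y)(\phi_x\phi_y)_+\big).
\end{equation}
By Lupu's theorem \cite{Lupu}, the open clusters are the vertex sets of the clusters of the metric graph loop soup of intensity $\frac12$, and $s^2/2$ is its occupation field. They are also the vertex sets of the sign clusters of the metric graph GFF. For a cluster $C$ we set
\[
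\mu_C(f)=\sum_{x\in C}s_xf(x).
\]

For the nearest-neighbor lattice with $3\le d\le5$, Werner \cite{Werner} conjectured that these clusters have a scaling limit of dimension $\frac d2+1$. The matching one-arm estimates were obtained in a series of works including \cite{DW,DPR1,DPR2,CDarm}. Cai and Ding \cite{CDgap} showed that for $d=3$ the limit, of dimension $\frac52$, cannot consist of the clusters of the Brownian loop soup, whose dimension is strictly smaller; see also \cite{JL,Gao} for the Brownian clusters. They then proved in \cite{CDlimit} that the limit exists, is conformally invariant, and is a random gluing of Brownian loops. Its dimension is computed in \cite{CDlimit,DPR3}.

To our knowledge, \cite{CDlimit} is the only previous scaling limit theorem for a critical percolation model on a three-dimensional lattice outside the mean-field regime. It produces a single object in $\R^3$, and it raises the question of whether this object belongs to a wider picture, as $\mathrm{CLE}_4$ does in the plane. Long-range models are natural candidates, since their exponents vary with the decay of the interaction. For long-range Bernoulli percolation below its upper critical dimension, see Hutchcroft \cite{Hut}.

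Throughout the paper we fix $d\ge1$ and
\begin{equation}\label{eq:range}
\frac d3<\sigma<\min(d,2),\qquad \nu:=d-\sigma,\qquad D:=\frac{d+\sigma}2=d-\frac\nu2=\sigma+\frac\nu2 .
\end{equation}
The condition $\sigma>d/3$ is equivalent to $D>\nu$, and plays the role of $d<6$. Let $j:\Z^d\setminus\{0\}\to(0,\infty)$ be an even function such that $|x|^{d+\sigma}j(x)$ has a positive finite limit as $|x|\to\infty$. On $\eps\Z^d$ we use the conductances $J(x,y)=\eps^{\nu}j((x-y)/\eps)$. After multiplying $j$ by a constant, the Green's function converges as $\eps\to0$ to
\[
\cG(x,y):=|x-y|^{-\nu}.
\]
We define clusters by \eqref{eq:rule} and attach to each of them the measure $\mu^\eps_C=\eps^d\sum_{x\in C}s_x\delta_x$.

Let $C_c^+$ be the set of nonnegative continuous functions on $\R^d$ with compact support. By the \emph{law} of a countable random collection $(\mu_n)$ of measures we mean the laws of the point processes
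\begin{equation}\label{eq:pp}
\sum_n\delta_{(\mu_n(f_1),\dots,\mu_n(f_k))}\quad\text{on }[0,\infty)^k\setminus\{0\},\qquad k\ge1,\ f_1,\dots,f_k\in C_c^+ .
\end{equation}
Convergence in law means convergence in distribution of all these point processes. A M\"obius map $T$ with scale factor $|T'|$ acts on functions and measures by
\[
T^*f=|T'|^D\,(f\circ T),\qquad (T\mu)(f)=\mu(T^*f).
\]

\begin{theorem}\label{thm:main}
Assume \eqref{eq:range}. There is a countable random collection $(\mu_n)$ of nonzero Radon measures on $\R^d$, whose law depends only on $d$ and $\sigma$, with the following properties.
\begin{enumerate}
\item As $\eps\to0$, the collection $(\mu_C^\eps)$ converges in law to $(\mu_n)$.
\item If $(\xi_n)$ are independent fair signs, then $\sum_n\xi_n\mu_n$ is the centered Gaussian field with covariance $\cG$.
\item For every M\"obius map $T$, the collection $(T\mu_n)$ has the same law as $(\mu_n)$.
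\item Almost surely, for every $n$ and $\mu_n$-almost every $x$,
\[
\lim_{r\to0}\frac{\log\mu_n(B(x,r))}{\log r}=\frac{d+\sigma}2 .
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:three}
For every $k\ge2$, the measures
\[
\eps^{dk}\sum_{x_1,\dots,x_k\in\eps\Z^d}\E\big[s_{x_1}\cdots s_{x_k};\ x_1,\dots,x_k\text{ lie in one cluster}\big]\,\delta_{(x_1,\dots,x_k)}
\]
converge vaguely to a M\"obius covariant limit. For $k=3$ the limit has density
\[
C(d,\sigma)\,\big(|x-y|\,|y-z|\,|z-x|\big)^{-\nu/2},\qquad 0<C(d,\sigma)<\infty .
\]
\end{corollary}

\begin{remark}
(1) For $d=3$ the range is $1<\sigma<2$. The cluster dimension thus takes every value between $2$, the dimension of one Brownian loop, and $\frac52$, the dimension in \cite{CDlimit}.

(2) Item (2) decomposes the fractional Gaussian field \cite{LSSW} into signed cluster measures, with no remainder. Decompositions of this kind go back to Camia and Newman \cite{CN} for the planar Ising field, and to Aru, Lupu and Sep\'ulveda \cite{ALS2} for the planar GFF.

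(3) The underlying walk converges to the $\sigma$-stable process. A $\frac\sigma2$-stable subordinator $S$ satisfies $\int_0^\infty t^{-1}\P(S_t\in du)\,dt=\frac\sigma2u^{-1}du$. Hence the stable loop soup of intensity $\frac12$ is a Brownian loop soup of intensity $\frac\sigma4$, each loop being observed on a random set of times. In this sense the family in $\R^3$ is indexed by the Brownian intensities in $(\frac14,\frac12)$. We do not use this fact.

(4) The theorem concerns cluster measures. We do not prove joint convergence with the loops, and we do not treat $\sigma\le d/3$. The proof uses the long edges, so it does not cover the nearest-neighbor case of \cite{CDlimit}.
\end{remark}

We now state the main new ingredient. A \emph{source} is a nonnegative function on $V$. For sources $\ff=(f_1,\dots,f_k)$ put $F=\sum_if_i$ and
\begin{equation}\label{eq:Z}
Z(\ff):=\E\prod_C\Phi\big(\mu_C(f_1),\dots,\mu_C(f_k)\big),\quad
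\Phi(a):=e^{-\sum_ia_i}\Big(1+\frac12\sum_i(e^{2a_i}-1)\Big).
\end{equation}
Expanding the product gives each cluster a label in $\{0,\dots,k\}$. Label $0$ has weight $e^{-\mu_C(F)}$, and label $i\ge1$ has weight $\frac12e^{-\mu_C(F)}(e^{2\mu_C(f_i)}-1)$. Let $\NN_\ff$ be the resulting measure on labelled configurations. Its total mass is $Z(\ff)$.

One may think of $f_i$ as the coupling to a boundary vertex $i$ with a positive boundary value. Then $e^{-G(F,F)/2}Z(\ff)$ is the probability that no cluster joins two of these terminals. For $k=2$ we have $\Phi(a)=\cosh(a_1-a_2)$, so
\begin{equation}\label{eq:two}
Z(f_1,f_2)=\exp\big(\tfrac12G(f_1-f_2,f_1-f_2)\big).
\end{equation}
This is the two-terminal formula of Lupu and Werner \cite{LW}. For $k\ge3$ the covariance on the support of $F$ no longer determines $Z$. The next theorem measures the defect exactly. The \emph{trace} of a network on $W\subset V$ is the network with Green's function $G|_{W\times W}$. For $W=V\setminus\{y\}$ it is the star--mesh transformation at $y$.

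\begin{theorem}\label{thm:star}
Let $y$ be a vertex of a network, with $F(y)=0$. For $t\ge0$, add $t$ to the entry $G(y,y)$. The result is the Green's function of a network, and in that network
\begin{equation}\label{eq:star}
\frac{d}{dt}Z(\ff)=-\sum_{a,b\ne y}J(y,a)J(y,b)\,\NN_\ff\big(s_as_b;\ \mathsf T_{y,a,b}\big),
\end{equation}
where $\mathsf T_{y,a,b}$ is the event that $y,a,b$ carry three distinct nonzero labels. As $t\to\infty$, $Z(\ff)$ tends to its value in the trace on $V\setminus\{y\}$. In particular, star--mesh transformations can only decrease $Z$.
\end{theorem}

To prove Theorem \ref{thm:main}, we replace the field by noisy block averages, one dyadic scale at a time. The long edges ensure that the block averages again form a network. By \eqref{eq:star}, the error at each step is an expected number of vertices at which three macroscopic clusters meet, and we show that it is polynomially small in the block size. This reduces the lattice to a network of bounded size, where convergence is elementary. The functions $Z$ then determine the limit law.

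Noisy block averages are the Gaussian block spins of Bell and Wilson \cite{BW}. Proving a scaling limit by comparing different meshes is the strategy of Kozma \cite{Kozma}, which also underlies \cite{CDlimit}. We use no result of these papers.

\textbf{Organization of this paper.} Section \ref{sec:pre} collects facts about networks, and Section \ref{sec:star} proves Theorem \ref{thm:star}. Section \ref{sec:coarse} compares block networks, assuming one estimate that is established in Section \ref{sec:thin}. Items (1) and (2) of Theorem \ref{thm:main} are proved in Section \ref{sec:limit}. The remaining items and Corollary \ref{cor:three} are proved in Section \ref{sec:conf}.

\textbf{Statements about constants.} We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$. The positive constants $c,C$ may change from line to line. They may depend on $d,\sigma,j$, on the test functions, and on auxiliary parameters once these are fixed. They never depend on the mesh, the block size or the parameter $t$.

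\section{Preliminaries}\label{sec:pre}

\textbf{The law of the clusters.} Let $\omega$ be the set of open edges. Summing over the signs of $\phi$ shows that $(s,\omega)$ has density
\begin{equation}\label{eq:density}
\frac{2^{\#\{\text{clusters}\}}}{(2\pi)^{|V|/2}(\det G)^{1/2}}\prod_xe^{-L(x,x)s_x^2/2}\prod_{xy}e^{-J(x,y)s_xs_y}\prod_{xy\in\omega}\big(e^{2J(x,y)s_xs_y}-1\big).
\end{equation}
Given $(s,\omega)$, the clusters have independent fair signs. Therefore, for all real $f$ and $g$,
\begin{equation}\label{eq:second}
\E\sum_C\mu_C(f)\mu_C(g)=G(f,g),\qquad Y_f:=\sum_C\mu_C(f)^2=\E\big[\la\phi,f\ra^2\mid s,\omega\big].
\end{equation}
By Jensen's inequality, the moments and exponential moments of $Y_f$ are at most those of $\la\phi,f\ra^2$. Since $0<\Phi(a)\le\cosh(\sum_ia_i)$ on $[0,\infty)^k$, we also have
\begin{equation}\label{eq:Zbound}
\E\Big(\prod_C\Phi\Big)^p\le e^{p^2G(F,F)/2},\qquad p\ge1 .
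\end{equation}
The function $Z$ is continuous in $(L,\ff)$. It is unchanged if each $\phi_x$ is multiplied by a positive number and each $f_i(x)$ is divided by the same number.

\textbf{Removing the cluster of a source.} A \emph{potential} is a function $\kappa:V\to[0,\infty]$. We write $L+\kappa$ for the network on $\{\kappa<\infty\}$ with $\kappa$ added to the diagonal, and $G^\kappa$ for its Green's function, extended by zero. The kernel $G-G^\kappa$ is nonnegative and positive semidefinite. For a set $K$, we write $G^K$ when $\kappa$ is infinite on $K$ and zero elsewhere.

Under $\NN_\ff$, let $K_i$ be the set of vertices with label $i$, and let $\psi_i=s\1_{K_i}$. For a single source $f$ we drop the index and use the probability measure $\P_f=e^{-G(f,f)/2}\NN_f$. A superscript indicates the network when needed. The next lemma is a form of the Markov property of the metric graph GFF.

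\begin{lemma}\label{lem:markov}
One can adjoin to $\P_f$ a random potential $\kappa$, infinite exactly on $K$, such that given $(\psi,\kappa)$ the configuration outside $K$ is that of the network $L+\kappa$. Moreover, for nonnegative functionals $A$ of $\psi_1$ and $B$ of $(\psi_2,\dots,\psi_k)$,
\begin{equation}\label{eq:peel}
\NN_\ff(AB)=e^{G(f_1,f_1)/2}\,\E_{f_1}\Big[A(\psi)\,e^{-\la\psi,F-f_1\ra}\,\NN^{L+\kappa}_{f_2,\dots,f_k}(B)\Big].
\end{equation}
\end{lemma}

\begin{proof}
Fix $K$ and the configuration in $K$. By \eqref{eq:density}, the weight of the rest under $\NN_f$ is the weight for the restriction of $L$ to $V\setminus K$, multiplied by $\prod_{x\notin K}e^{-h_xs_x}$, where $h_x=f(x)+\sum_aJ(x,a)\psi(a)$. Write $e^{-hs}=\int e^{-\kappa s^2/2}\pi_h(d\kappa)$, where $\pi_h$ is the law of the time at which Brownian motion hits $h$. Keeping the integration variables defines $\kappa$ and proves the first claim. The further sources contribute the factor $e^{-\la\psi,F-f_1\ra}$ on $K$, and their own label weights on the other clusters. This gives \eqref{eq:peel}.
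\end{proof}

The same argument applies without sources. Mark each vertex independently with probability $1-e^{-h(x)s_x}$, and let $K$ be the union of the clusters containing a mark. Given $K$, the rest is a mixture of networks $L+\kappa$ with $\kappa=\infty$ on $K$. By \eqref{eq:second},
\begin{equation}\label{eq:marks}
\E\sum_C\mu_C(f)\mu_C(g)e^{-\mu_C(h)}\le\E\,G^K(f,g),\qquad f,g,h\ge0 .
\end{equation}

The following estimates are usually derived from an exploration martingale, as in \cite{LW,DW}.

\begin{lemma}\label{lem:moments}
Let $f,g$ be sources, $y\in V$ and $\lambda\in\R$. Then $\E_f\psi=Gf$, and
\begin{align}
\E_f\la\psi,g\ra^2&\le G(f,g)^2+2G(f,g)\,G(g,g)^{1/2},\label{eq:var}\\
\P_f(y\in K)&\le Gf(y)\,G(y,y)^{-1/2},\label{eq:onept}\\
\E_f\exp\Big(\lambda\la\psi,g\ra-\frac{\lambda^2}2(G-G^\kappa)(g,g)\Big)&=e^{\lambda G(f,g)}.\label{eq:exp}
\end{align}
\end{lemma}

\begin{proof}
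Give the clusters in $K$ the sign $+$ and the others independent fair signs. A cluster with sign $\pm$ then has total weight $\frac12e^{\pm\mu_C(f)}$. So the signed field $\phi$ is Gaussian with mean $Gf$ and covariance $G$. Given $(\psi,\kappa)$, the field $\phi-\psi$ is centered Gaussian with covariance $G^\kappa$. This proves the formula for the mean and \eqref{eq:exp}. It also gives $\P_f(y\in K)=\E_f\operatorname{sign}\phi_y$, and hence \eqref{eq:onept}.

For $M\ge0$ and a symmetric random variable $W$, we have
\[
M^2\le\E\big[(M+W)|M+W|\big]\le M^2+2M\,\E|W| .
\]
Apply the first inequality to $\la\phi,g\ra$ conditionally on $(\psi,\kappa)$, and the second one unconditionally. This proves \eqref{eq:var}.
\end{proof}

\textbf{Monotonicity.} We write $(V',L')\preceq(V,L)$ if $V'\subset V$ and $L'\ge L$ entrywise on $V'\times V'$.

\begin{lemma}\label{lem:mono}
If $(V',L')\preceq(V,L)$, then for every source $f$, including $f=0$, the measures $\P^{L'}_f$ and $\P^L_f$ can be coupled so that $s'\le s$, $\omega'\subset\omega$ and $K'\subset K$.
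\end{lemma}

\begin{proof}
We use the isomorphism theorem of \cite{Lupu}, in the form with boundary values given in \cite[Section 2]{ALS1}. Give a continuous-time path $\gamma$ the weight
\[
\prod_{\text{jumps }xy}J(x,y)\cdot\exp\Big(-\int L(\gamma_u,\gamma_u)\,du\Big).
\]
Take the loop soup of intensity $\frac12$ for these weights. Add an independent Poisson process of paths, with intensity $\frac12f(\text{start})f(\text{end})$ times the weight. Let $s^2/2$ be the total occupation field. Open the traversed edges, and open every other edge with probability $1-e^{-J(x,y)s_xs_y}$. Attach the endpoints of the paths to the source, and attach every other vertex with probability $1-e^{-f(x)s_x}$. The theorem states that $s$, $\omega$ and the union $K$ of the attached clusters have law $\P_f$. Every step of this construction is increasing for $\preceq$.
\end{proof}

\begin{lemma}\label{lem:cont}
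The following bounds hold with constants depending only on $k$ and on upper bounds for $G(F,F)$ and $G(F',F')$.
\begin{enumerate}
\item $|Z(\ff)-Z(\ff')|\lesssim\sum_iG(f_i-f_i',f_i-f_i')^{1/2}$.
\item If $F$ is supported in $W$, then passing to the trace on $W$ changes $Z(\ff)$ by at most $C\,(G-G^{V\setminus W})(F,F)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\Psi=\log\Phi$ has bounded second derivatives on $[0,\infty)^k$, and $\Psi$ and $\nabla\Psi$ vanish at $0$. Writing $|\cdot|$ for the $\ell^1$ norm, we get
\[
|\Psi(a)-\Psi(b)|\lesssim(|a|+|b|)\,|a-b|,\qquad|\Psi(a+b)-\Psi(a)-\Psi(b)|\lesssim|a||b| .
\]
For positive numbers, $|P-P'|\le(P+P')\min(1,|\log P-\log P'|)$. In (1), the logarithms of the two products differ by at most $C(Y_F+Y_{F'})^{1/2}\sum_iY_{f_i-f_i'}^{1/2}$. The claim follows from H\"older's inequality, \eqref{eq:second} and \eqref{eq:Zbound}.

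For (2), the restriction $L|_{W\times W}$ precedes both $L$ and the trace on $W$, the latter being a Schur complement. Apply Lemma \ref{lem:mono} with $f=0$ to either pair. Each cluster of the larger network is a union of clusters of the smaller one, with some extra mass. So the logarithms differ by at most $C$ times the increase of $Y_F$, whose mean is $(G-G^{V\setminus W})(F,F)$. We conclude by Cauchy--Schwarz.
\end{proof}

\textbf{The lattice.} We call the points of $\eps\Z^d$ \emph{sites}, and let $m$ be the measure giving mass $\eps^d$ to each site. Thus $\mu_C^\eps(f)=\mu_C(fm)$. The walk on $\Z^d$ with steps proportional to $j$ satisfies $p_n(0,x)\lesssim\min(n^{-d/\sigma},n|x|^{-d-\sigma})$ by \cite{BL}. With the local limit theorem for stable laws \cite{Rv}, this shows that its Green's function is asymptotic to a multiple of $|x|^{-\nu}$. In our normalization,
\begin{equation}\label{eq:green}
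G(x,y)\asymp(\eps+|x-y|)^{-\nu},\qquad G(x,y)/\cG(x,y)\to1\ \text{ as }|x-y|/\eps\to\infty .
\end{equation}
By Lemma \ref{lem:mono}, the lattice configuration is the increasing limit of the configurations for the restrictions of $L$ to finite boxes. Hence Lemma \ref{lem:cont}(2), the first identity in \eqref{eq:second} and the moment bounds extend to the lattice.

We will use a Poincar\'e inequality in dual form. Let the sets $b$ have bounded overlap and diameters at most $\ell$, with $m(b)\gtrsim\operatorname{diam}(b)^d$. Let $g_b$ be supported in $b$ with $m(g_b)=0$. Then
\begin{equation}\label{eq:poinc}
G\Big(\sum_bg_bm,\sum_bg_bm\Big)\lesssim\ell^\sigma\sum_bm(g_b^2).
\end{equation}
Indeed, $J(x,y)\gtrsim m(x)m(y)|x-y|^{-d-\sigma}$. So the squared $L^2(b,m)$ distance from a function $v$ to its average on $b$ is at most $C\ell^\sigma$ times its Dirichlet energy inside $b$. Now use $G(\varrho,\varrho)=\sup_v\la\varrho,v\ra^2/\la v,Lv\ra$.

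\section{The star--mesh identity}\label{sec:star}

In this section we prove Theorem \ref{thm:star}. We integrate by parts in a model with $q$ colors, and then set $q=2$ in its Fortuin--Kasteleyn expansion \cite{FK}.

Write $\ell=L(y,y)$. Adding $t$ to $G(y,y)$ replaces $L(a,b)$ by
\[
L(a,b)-\frac{t\,L(a,y)L(y,b)}{1+t\ell}.
\]
The off-diagonal entries remain nonpositive, so this is a network. If we divide $\phi_y$ by $\sqrt t$ and let $t\to\infty$, then $y$ becomes an isolated vertex, while the covariance elsewhere is unchanged. This proves the statement about the limit. It remains to prove \eqref{eq:star} at $t=0$.

For an integer $q\ge k$, give each vertex a number $s_x\ge0$ and a color $c_x\in\{1,\dots,q\}$. Let $[\,\cdot\,]_q$ denote the sum over colors and the integral over $s$ with the weight
\[
\exp\Big(-\frac12\sum_{a,b}L(a,b)s_as_b(2\cdot\1_{c_a=c_b}-1)+\sum_{i,x}f_i(x)s_x(2\cdot\1_{c_x=i}-1)\Big).
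\]
The quadratic part is at most $-\frac12\la s,Ls\ra$, so all integrals converge. Expand the factor of each edge as
\[
e^{-Js_as_b}\big(1+(e^{2Js_as_b}-1)\1_{c_a=c_b}\big).
\]
Then expand the source factor of a cluster $C$ of color $c$ as
\[
e^{-\mu_C(F)}\Big(1+\sum_i\1_{c=i}\,(e^{2\mu_C(f_i)}-1)\Big).
\]
A cluster with label $i\ge1$ has color $i$, while a cluster with label $0$ has $q$ possible colors. Hence $[1]_q$ is a polynomial in $q$. By \eqref{eq:density}, its value at $q=2$ is $(2\pi)^{|V|/2}(\det G)^{1/2}Z(\ff)$.

Put $H_c=\sum_{a\ne y}J(y,a)s_a\1_{c_a=c}$, $H=\sum_cH_c$ and $b_c=2H_c-H$. Since $\frac d{dt}L(a,b)=-L(a,y)L(y,b)$, we have $\frac d{dt}[1]_q=\frac12[\Theta]_q$, where
\[
\Theta=\ell^2s_y^2-2\ell s_yb_{c_y}+2\sum_cH_c^2-H^2
=(\ell s_y-b_{c_y})^2-2\sum_{\substack{c\ne c'\\ c,c'\ne c_y}}H_cH_{c'} .
\]
The last sum is over ordered pairs. As $F(y)=0$, the weight depends on $(s_y,c_y)=(s,c)$ only through the factor $e^{-\ell s^2/2+b_cs}$. Moreover,
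\[
\sum_c\int_0^\infty\big((\ell s-b_c)^2-\ell\big)e^{-\ell s^2/2+b_cs}\,ds=-\sum_cb_c=(q-2)H .
\]
Let $[\,\cdot\,]'_q$ be the integral for the restriction of $L$ to $V\setminus\{y\}$. We have shown that
\begin{equation}\label{eq:q}
\frac d{dt}[1]_q-\frac\ell2[1]_q=\frac{q-2}2[H]_q'-\sum_{a,b\ne y}J(y,a)J(y,b)\big[s_as_b\1_{c_y,c_a,c_b\text{ distinct}}\big]_q .
\end{equation}
By the same expansion, every term is a polynomial in $q$. So \eqref{eq:q} also holds at $q=2$, where the first term on the right vanishes.

Consider the last term for fixed clusters and labels. It vanishes if two of $y,a,b$ share a cluster or a nonzero label. Otherwise, if one of the three clusters has label $0$, we choose its color last and obtain a factor $q-2$. Thus only $\mathsf T_{y,a,b}$ contributes at $q=2$, and on this event the three colors are automatically distinct. Finally, $\frac d{dt}\log(\det G)^{1/2}=\ell/2$. Dividing \eqref{eq:q} by $(2\pi)^{|V|/2}(\det G)^{1/2}$ gives \eqref{eq:star}. \qed

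\medskip
We will use the identity through the following consequence. For a potential $\kappa$, let $\kappa_y$ be equal to $0$ at $y$ and to $\kappa$ elsewhere. Set
\[
w(y):=\sum_{a\ne y}J(y,a)\,G^\kappa F(a).
\]

\begin{corollary}\label{cor:flux}
In Theorem \ref{thm:star}, with a constant depending only on $k$ and an upper bound for $G(F,F)$,
\begin{equation}\label{eq:dZ}
\Big|\frac d{dt}Z(\ff)\Big|\lesssim\sum_i\E_{f_i}\big[\1_{y\in K}\,w(y)^2\big].
\end{equation}
If $L\1\ge0$, then almost surely
\begin{equation}\label{eq:flux}
\sum_{y\in K}w(y)\le\sum_xF(x),\qquad w(y)\le L(y,y)\,G^{\kappa_y}F(y).
\end{equation}
\end{corollary}

\begin{proof}
Suppose that $y,a,b$ have labels $i,i',i''$. Apply \eqref{eq:peel} to these three sources in turn, and bound the remaining mass by \eqref{eq:Zbound}. Once $K_i$ has been removed, further removals only decrease the Green's function. By Lemma \ref{lem:moments}, the conditional means of $\psi_{i''}(b)$ and then of $\psi_{i'}(a)$ are at most $G^\kappa F(b)$ and $G^\kappa F(a)$. This gives \eqref{eq:dZ}.

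The function $u=G^\kappa F$ satisfies $Lu=-w$ on $K$ and $Lu\le F$ elsewhere, and $\la Lu,\1\ra\ge0$. This is the first bound in \eqref{eq:flux}. The second follows from $G^\kappa F\le G^{\kappa_y}F$ and the equation for $G^{\kappa_y}F$ at $y$.
\end{proof}

\section{Comparison of block networks}\label{sec:coarse}

Fix $f_1,\dots,f_k\in C_c^+$ and a constant $\Lambda\ge1$. For $\eps\le r\le1$, a \emph{level at scale $r$} is a finite family $\cP$ of disjoint sets of sites, called \emph{cells}. Each cell $Q$ carries a probability measure $p_Q$ and a number $v_Q$. We require the following.
\begin{enumerate}
\item[(i)] The cells have diameters at most $\Lambda r$, lie in $B(0,\Lambda/r)$, and cover the sites at which some $f_i$ is positive. Every point of $B(0,1/(\Lambda r))$ is within distance $\Lambda r$ of a cell.
\item[(ii)] $p_Q\le\Lambda r^{-d}m$.
\item[(iii)] $2p_Q(x)p_Q(x')\le v_QJ(x,x')$ for all $x\ne x'$.
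\item[(iv)] $\Lambda^{-1}\le r^\nu v_Q\le\Lambda$.
\end{enumerate}
When $r\le\Lambda\eps$ we also allow the \emph{site level}, whose cells are single sites and for which (iv) is replaced by $v_Q=0$. Since $2d-\nu=d+\sigma$, condition (iii) follows from (i) and (ii) as soon as $r^\nu v_Q$ is large enough.

The block field is $\phi_Q=\la\phi,p_Q\ra+\sqrt{v_Q}\,\zeta_Q$, where the $\zeta_Q$ are independent standard Gaussians. We will see that its covariance is the Green's function of a network. Let $Z(\cP)$ be the value of $Z$ in this network with the sources $f_i^\cP(Q)=m(f_i\1_Q)$.

\begin{proposition}\label{prop:step}
Any two levels $\cP,\cP'$ at scale $r$ satisfy $|Z(\cP)-Z(\cP')|\lesssim r^c$.
\end{proposition}

\subsection{The extended network}

We may assume that at most one of the two levels is a site level, since we can pass through a third level. The joint energy of $\phi$ and of the two block fields is
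\[
\la\phi,L\phi\ra+\sum_Q(\phi_Q-\la\phi,p_Q\ra)^2/v_Q ,
\]
where a cell with $v_Q=0$ is identified with its site. This is a Dirichlet form without killing. The conductance between $Q$ and $x$ is $p_Q(x)/v_Q$. The conductance between two sites is $J(x,x')-\sum_Qp_Q(x)p_Q(x')/v_Q$, which is nonnegative by (iii). This is where we use the long edges.

Let $X$ be the Markov chain on sites and cells whose jump rates are these conductances. We write $P_a$ and $E_a$ for its law started at $a$. Its Green's function $G$ is the covariance of the joint field. The restriction of $G$ to a finite set $V$ is the Green's function of $X$ observed on $V$, and thus defines a network with $L\1\ge0$. For a potential $\kappa$ on $V$, the kernel $G^\kappa$ is the Green's function of $X$ killed at rate $\kappa$. All this remains true if some $v_Q$ are increased.

By \eqref{eq:poinc} and (iv),
\[
G(f_i^\cP-f_im,\,f_i^\cP-f_im)\lesssim r^\sigma+\sum_Qf_i^\cP(Q)^2v_Q\lesssim r^\sigma ,
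\]
and likewise for $\cP'$. By Lemma \ref{lem:cont}(1), moving the sources from $\cP$ to $\cP'$ within the network on $\cP\sqcup\cP'$ changes $Z$ by $O(r^{\sigma/2})$.

Call the two levels $V_0$ and $V_1$, in either order, and put the sources on $V_0$. Let $V=V_0\sqcup V_1$. To prove Proposition \ref{prop:step}, it now suffices to show that passing from $V$ to the trace on $V_0$ changes $Z$ by $O(r^c)$.

We change units by dividing lengths by $r$ and multiplying the field by $r^{\nu/2}$. The lattice then has mesh $\eps/r$, and the cells have size of order $1$. Put $N=1/r$, which we may assume large. We keep the notation $f_i$ and $F$ for the sources on $V_0$, so that $F\lesssim N^{-D}\1_{B(0,CN)}$. Add $t\ge0$ to $v_Q$ for all $Q\in V_1$. Until the end of Section \ref{sec:thin}, $L$ denotes the resulting network on $V$ and $Z_t$ the resulting value of $Z$. We locate each cell at one of its sites, and extend $m$ by zero to the vertices that are not sites.

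The following bounds are uniform in $t$. By \eqref{eq:green} and (ii),
\begin{equation}\label{eq:E1}
G(a,b)\asymp(1+|a-b|)^{-\nu}\quad\text{if }b\in V_0\text{ or }|a-b|\ge1,
\end{equation}
and the lower bound holds for all $a,b$. For every ball $B$ of radius $\rho\ge1$,
\begin{equation}\label{eq:E2}
G(m\1_B)+G\1_{V_0\cap B}\lesssim\rho^\sigma,\qquad GF(a)\lesssim N^{\nu/2}(N+|a|)^{-\nu}.
\end{equation}
Since $1/L(y,y)$ is the variance of $\phi_y$ given the other variables in $V$,
\begin{equation}\label{eq:E3}
L(y,y)\lesssim(1+t)^{-1},\qquad y\in V_1 .
\end{equation}
Here we used (iv) or, for the site level, the fact that the total conductance at a site is bounded.

Fix $0<\beta<\sigma$ and $\rho\ge1$. Let $\chi(x)=(\rho^2+|x-y|^2)^{\beta/2}$ on sites, and $\chi(Q)=\la\chi,p_Q\ra$ on cells. The generator of $X$ applied to $\chi$ equals the lattice generator at the sites, and vanishes elsewhere. As $j$ is even, a second-order Taylor expansion bounds it by $C\rho^{\beta-\sigma}m$. By Dynkin's formula and Fatou's lemma, for $a\in B(y,\rho)$ and every finite stopping time $\tau$,
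\begin{equation}\label{eq:E4}
E_a|X_\tau-y|^\beta\lesssim\rho^\beta+\rho^{\beta-\sigma}E_a\int_0^\tau m(X_u)\,du .
\end{equation}

\subsection{Proof of Proposition \ref{prop:step}}

By \eqref{eq:flux}, the total flux into $K$ is $O(N^{\nu/2})$, while each term is $O(N^{-\nu/2})$. So the sum of \eqref{eq:dZ} over $y$ is bounded, and we need to gain a small power of $N$. The gain comes from the fact that $K$ screens most of its own points.

\begin{proposition}\label{prop:thin}
For every $\eta>0$ there is $c>0$ such that, for all $i$, all $t\ge0$ and all $y\in V_1\cap B(0,N^{3/2})$,
\begin{equation}\label{eq:thin}
\P_{f_i}\big(y\in K,\ G^{\kappa_y}F(y)\ge N^{-\nu/2-c}\big)\lesssim N^{-\nu/2-\sigma+\eta}.
\end{equation}
\end{proposition}

We postpone the proof to Section \ref{sec:thin}. Fix $\eta=\nu/(4d+4)$. Call $y\in V_1\cap K$ \emph{thin} if $|y|\le N^{1+\eta}$ and the event in \eqref{eq:thin} occurs. By \eqref{eq:flux}, \eqref{eq:E2} and \eqref{eq:E3}, every other $y\in V_1\cap K$ has $w(y)\lesssim N^{-\nu/2-c}(1+t)^{-1}$. Since $\sum_xF(x)\lesssim N^{\nu/2}$, these points contribute $O(N^{-c}(1+t)^{-1})$ to $\sum_yw(y)^2$. The expected contribution of the thin points is at most
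\[
CN^{d(1+\eta)}\cdot N^{-\nu/2-\sigma+\eta}\cdot N^{-\nu}(1+t)^{-2}=CN^{-\nu/4}(1+t)^{-2}.
\]
We also have the crude bound $\sum_{y\in V_1}w(y)^2\lesssim N^{2d}(1+t)^{-2}$. Summing \eqref{eq:dZ} over $y\in V_1$ and integrating, we obtain
\[
|Z_0-Z_\infty|\lesssim\int_0^\infty\min\Big(\frac{N^{-c}}{1+t},\frac{N^{2d}}{(1+t)^2}\Big)dt\lesssim N^{-c}\log N .
\]
As in Section \ref{sec:star}, $Z_\infty$ is the value in the trace on $V_0$. This completes the proof. \qed

\section{Thin points of a cluster}\label{sec:thin}

This section proves Proposition \ref{prop:thin}. The idea is to place a competing source around $y$ at all scales. A cluster that is thin at $y$ hardly feels this source. But the cluster of the competing source screens $y$ so well that a walk from $y$ survives to distance $N$ with probability close to $N^{-\sigma}$, the cost of a single long jump. The symmetry of \eqref{eq:peel} in the two sources links these facts.

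\subsection{Screening by independent cubes}

Let $b\subset B(0,N^2/\Lambda)$ be a cube of side $\ell$. Let $L_b$ be the restriction of $L$ to $V\cap b$, with Green's function $G_b$. Put $h_b=\ell^{-D}\1_{V_0\cap b}$, and let $\psi_b$ be the restriction of $\psi$ to $V_0$ under $\P^{L_b}_{h_b}$. The next lemma is the only place where we use $\sigma>d/3$.

\begin{lemma}\label{lem:seed}
There is $\ell_0$ such that, for $\ell\ge\ell_0$, we have $G_b(h_b,h_b)\asymp1$ and
\begin{equation}\label{eq:seed}
\E\psi_b(x)\lesssim\ell^{-\nu/2},\qquad\E\la\psi_b,\1\ra\gtrsim\ell^D,\qquad\E\,G(\psi_b,\psi_b)\lesssim\ell^{2D-\nu}.
\end{equation}
\end{lemma}

\begin{proof}
The kernel $G_b$ lies between $G$ and the Green's function of $X$ killed on leaving $b$. By \eqref{eq:E1}, the latter is at least $G(x,x')-C\ell^{-\nu}\gtrsim\ell^{-\nu}$ when $x$ and $x'$ are within distance $c\ell$ of the center. With \eqref{eq:E2} and $\E\psi=G_bh_b$, this proves all claims but the last one.

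For a cube $e$ of side $1\le\rho\le C\ell$, the bound \eqref{eq:var} gives
\[
\E\la\psi_b,\1_e\ra^2\lesssim\rho^{2d}\ell^{-\nu}+\rho^{d+D}\ell^{-\nu/2}.
\]
By \eqref{eq:E1}, $G(\psi_b,\psi_b)\lesssim\sum_\rho\rho^{-\nu}\sum_e\la\psi_b,\1_e\ra^2$, where $\rho$ is dyadic and $e$ ranges over the dyadic cubes of side $\rho$. The expectation is therefore at most
\[
C\ell^d\sum_{\rho\le C\ell}\big(\rho^\sigma\ell^{-\nu}+\rho^{D-\nu}\ell^{-\nu/2}\big)\lesssim\ell^{2D-\nu},
\]
because $D>\nu$.
\end{proof}

\begin{lemma}\label{lem:screen}
Let a set $S$ of sites be covered by disjoint cubes $b$ with sides $\ell_b\in[\ell_0,\ell]$. Let $\psi_b$ be independent random measures on $V_0\cap b$ that satisfy \eqref{eq:seed}. Then there is a random measure $\varrho$, carried by the union of their supports, such that
\[
\E\,G(m\1_S-\varrho,\,m\1_S-\varrho)\lesssim\ell^\sigma m(S).
\]
In particular, $\E\,G^K(m\1_S,m\1_S)\lesssim\ell^\sigma m(S)$ if $K$ contains these supports.
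\end{lemma}

\begin{proof}
Take $\varrho=\sum_bm(S\cap b)\,\psi_b/\E\la\psi_b,\1\ra$. By independence, the expected energy of $\varrho-\E\varrho$ is at most
\[
C\sum_bm(S\cap b)^2\ell_b^{-\nu}\lesssim\ell^\sigma m(S).
\]
For a cell $Q$ located in $b$, we have $\E\varrho(Q)\lesssim m(S\cap b)\ell_b^{-d}$. The difference between $\E\varrho$ and $\sum_Q\E\varrho(Q)p_Q$ has energy $\sum_Q(\E\varrho(Q))^2v_Q\lesssim m(S)$. The difference between the latter measure and $m\1_S$ is bounded by \eqref{eq:poinc}, applied to the cubes enlarged by $\Lambda$. The last claim follows from $G^K\varrho=0$.
\end{proof}

\subsection{The competing source}

Fix $y$ as in Proposition \ref{prop:thin}. For a potential $\kappa$, let $p^\kappa(\rho)$ be the probability that $X$, started at $y$ and killed at rate $\kappa$, leaves $B(y,\rho)$ alive. Split the path at its exit times from the dyadic balls around $y$. By \eqref{eq:E2},
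\begin{equation}\label{eq:escape}
G^\kappa F(y)\lesssim N^{-\nu/2}\Big(N^{-\sigma}+\sum_{\rho\text{ dyadic},\,1\le\rho\le N}(\rho/N)^\sigma p^\kappa(\rho)\Big).
\end{equation}

\begin{lemma}\label{lem:killer}
For every $\eta\in(0,\sigma)$ there is a source $h$ on $V_0$ such that
\begin{equation}\label{eq:h}
h(x)\le C(1+|x-y|)^{-D}\1_{|x-y|\le CN}
\end{equation}
and $\E_h\,G^{\kappa_y}F(y)\lesssim N^{-\nu/2-\sigma+\eta}$.
\end{lemma}

\begin{proof}
Let $\beta=\sigma-\eta/2$. We will choose a large $A$, then a small $\delta$, and then a large $\rho_0$. Cover $\{\rho_0\le|x-y|\le AN\}$ by disjoint Whitney cubes $b$, whose sides are comparable to $\delta$ times their distance from $y$. For $\rho_0$ large, all sides exceed $\ell_0$. Put $h=\sum_bh_b$. The direct sum of the networks $L_b$ precedes $L$. By Lemma \ref{lem:mono}, under $\P_h$ the set $K$ contains independent sets $K_b$ with laws given by $\P_{h_b}^{L_b}$.

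Run $X$ from $y$ in stages, independently of the sets $K_b$. Stage $n$ starts at a point $a\in B(y,\rho_n)$ and ends at the exit time $\tau$ from $B(y,A\rho_n)$. We then put $\rho_{n+1}=|X_\tau-y|$. Let $S$ be the set of sites with $2\rho_n\le|x-y|\le A\rho_n$. During stage $n$ we kill $X$ only on the union $K'$ of the sets $K_b$ whose cubes meet $S$. This can only increase the survival probability. Different stages use different cubes, so the sets $K_b$ used in a stage are independent of the past.

Write $\rho=\rho_n$, and assume $\rho\le N$. Let $\vartheta$ be the hitting distribution of $S$ for the killed chain started at $a$. Then $G^{K'}\vartheta\le G(a,\cdot)$, so $G^{K'}(\vartheta,\vartheta)\lesssim\rho^{-\nu}$. By Cauchy--Schwarz and Lemma \ref{lem:screen},
\[
\E\,G^{K'}(m\1_S)(a)=\E\,G^{K'}(\vartheta,m\1_S)\le C\rho^{-\nu/2}\big((\delta A\rho)^\sigma(A\rho)^d\big)^{1/2}\le\rho^\sigma ,
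\]
provided $\delta$ is small in terms of $A$. The time spent in $B(y,2\rho)$ is controlled by \eqref{eq:E2}. Thus \eqref{eq:E4}, stopped at the killing time or at $\tau$, gives
\[
\E\big[\rho_{n+1}^\beta;\ \text{stage $n$ is survived}\mid\text{past}\big]\le C_0\rho_n^\beta ,
\]
where $C_0\ge1$ does not depend on $A$. Hence $C_0^{-n}\rho_n^\beta\1_{\text{alive}}$ is a supermartingale.

To leave $B(y,R)$ alive, the chain must reach $\rho_n\ge R/A$ alive. This takes at most $1+\log R/\log A$ stages. For $A$ large and $R\le N$, optional stopping gives
\[
\E_h\,p^{\kappa_y}(R)\lesssim R^{-\beta+\log C_0/\log A}\le R^{-\sigma+\eta}.
\]
The lemma follows from \eqref{eq:escape}.
\end{proof}

The next lemma is a deterministic estimate in the spirit of Wiener's test.

\begin{lemma}\label{lem:wiener}
Let $h$ be a source on $V_0$ satisfying \eqref{eq:h}. For every $\theta>0$ there is $c>0$ such that every potential $\kappa$ with $(G-G^\kappa)(h,h)\ge\theta\log N$ satisfies $G^\kappa F(y)\lesssim N^{-\nu/2-c}$.
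\end{lemma}

\begin{proof}
Let $B_n=B(y,2^n)$ and $g_n=2^{-nD}\1_{V_0\cap B_n}$, for $0\le n\le M:=\lceil\log_2(CN)\rceil$. Then $h\lesssim\sum_ng_n$, and
\begin{equation}\label{eq:gn}
\la g_n,\1\ra\lesssim2^{n\nu/2},\qquad Gg_n(a)\lesssim2^{n\nu/2}(2^n+|a-y|)^{-\nu}.
\end{equation}
Put $e_n=(G-G^\kappa)(g_n,g_n)\lesssim1$. By Cauchy--Schwarz and \eqref{eq:gn},
\[
\theta\log N\lesssim\sum_{n,n'}\min\big(\sqrt{e_ne_{n'}},\,2^{-|n-n'|\nu/2}\big).
\]
The sum over $n'$ is always $O(1)$, and it is $O(\gamma^{1/4})$ if $e_n<\gamma$. So for some $\gamma>0$ depending on $\theta$, at least $\gamma M$ indices satisfy $e_n\ge\gamma$. Call them good.

Fix a good $n$. Let $\zeta$ be the killing time, and let $\varrho$ be the distribution of $X_\zeta$ when the initial measure is $g_n$. Then $e_n=\la\varrho,Gg_n\ra$, and
\[
G\varrho(a)=(G-G^\kappa)g_n(a)=E_a\big[Gg_n(X_\zeta);\zeta<\infty\big].
\]
By \eqref{eq:gn}, there is $l$ depending on $\gamma$ such that $\varrho(B_{n+l})\gtrsim\gamma2^{n\nu/2}$. Let $\tau$ be the exit time from $B_{n+l'}$. If $l'-l$ is a large constant, \eqref{eq:E1} shows that the Green's function up to time $\tau$ is at least $c2^{-(n+l)\nu}$ on $B_{n+l}\times B_{n+l}$. By the strong Markov property, for $a\in B_n$,
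\[
c\gamma2^{-l\nu}2^{-n\nu/2}\le E_a\int_0^\tau\varrho(X_u)\,du=G\varrho(a)-E_aG\varrho(X_\tau)\le P_a(\zeta<\tau)\,\|Gg_n\|_\infty .
\]
Thus $P_a(\zeta<\tau)\ge c$. Also $E_a|X_\tau-y|^{\sigma/2}\lesssim2^{(n+l')\sigma/2}$, by \eqref{eq:E4} and \eqref{eq:E2}.

Now run $X$ from $y$ in rounds. Each round uses the smallest good $n$ such that $B_n$ contains the current position, and lasts until $\tau$. Let $\Delta$ be the number of good indices $n'\ge n$ with $X_\tau\notin B_{n'}$. In each round the chain is killed with probability at least $c$, and $\Delta$ has a bounded exponential moment. So $E[e^{c'\Delta};\text{survival}]\le1$ for a small $c'>0$. The probability of passing $K_0$ good indices alive is therefore at most $e^{-c'K_0}$.

At least $\gamma M/3$ good indices are smaller than $(1-\gamma/2)M$. For large $N$ we deduce that $p^\kappa(N^{1-\gamma/4})\le N^{-c}$. The claim follows from \eqref{eq:escape}.
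\end{proof}

\subsection{Proof of Proposition \ref{prop:thin}}

Let $f=f_i$, take $h$ from Lemma \ref{lem:killer}, and put $R=(G-G^\kappa)(h,h)$. Compute $\NN_{f,h}(y\in K_1)$ by \eqref{eq:peel} in two ways, removing first the cluster of $f$ or first that of $h$. This gives
\begin{equation}\label{eq:dual}
\E_f\big[\1_{y\in K}\,e^{-\la\psi,h\ra-R/2}\big]\le\E_h\big[\P_f^{L+\kappa}(y\in K)\big].
\end{equation}
The ratio $G^\kappa f(y)/G^\kappa(y,y)$ does not depend on the finite value of $\kappa(y)$. Also $G^{\kappa_y}(y,y)\ge1/L(y,y)\gtrsim1$, by \eqref{eq:E3}. Hence \eqref{eq:onept} yields
\[
\P_f^{L+\kappa}(y\in K)\le G^{\kappa_y}f(y)\,G^{\kappa_y}(y,y)^{-1/2}\lesssim G^{\kappa_y}F(y).
\]
By Lemma \ref{lem:killer}, the right side of \eqref{eq:dual} is $O(N^{-\nu/2-\sigma+\eta})$.

Set $\lambda=(D+1)/\eta$ and $\theta=\min(\eta,\lambda^{-2})$. If $c$ is small and $N$ is large, Lemma \ref{lem:wiener} shows that $(G-G^{\kappa_y})(h,h)\le\theta\log N$ on the event in \eqref{eq:thin}. Moreover,
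\[
(G^{\kappa_y}-G^\kappa)(h,h)\le\frac{(G^{\kappa_y}h(y))^2}{G^{\kappa_y}(y,y)}\lesssim1 ,
\]
since $Gh(y)\lesssim1$. So $R\le2\theta\log N$ on that event.

As $G(f,h)\lesssim1$, the identity \eqref{eq:exp} gives
\[
\P_f\big(R\le2\theta\log N,\ \la\psi,h\ra>\eta\log N\big)\lesssim N^{-\lambda\eta+\lambda^2\theta}\le N^{-\nu/2-\sigma}.
\]
On the other hand, \eqref{eq:dual} gives
\[
\P_f\big(y\in K,\ R\le2\theta\log N,\ \la\psi,h\ra\le\eta\log N\big)\lesssim N^{-\nu/2-\sigma+3\eta}.
\]
Since $\eta$ is arbitrary, this proves \eqref{eq:thin}. \qed

\section{Existence of the scaling limit}\label{sec:limit}

We prove Items (1) and (2) of Theorem \ref{thm:main} in three steps. First, the functions $Z$ converge. Second, small clusters are negligible. Third, the limits of $Z$ determine the law of the cluster measures.

\subsection{Convergence of $Z$}

For $f_1,\dots,f_k\in C_c^+$, let $Z^\eps(\ff)$ be the value of $Z$ on $\eps\Z^d$ with the sources $f_im$. By Lemma \ref{lem:cont}(2) and \eqref{eq:green}, it is within $O(\eps^{\nu/2})$ of its value for the site level in $B(0,1/\eps)$.

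For small dyadic $r\ge\eps$, let $\cP_r$ be the level formed by the dyadic cubes of side $r$ that meet $B(0,1/r)$. Here $p_Q$ is uniform and $v_Q=C_*r^{-\nu}$, for a large constant $C_*$. Apply Proposition \ref{prop:step} to consecutive scales and sum the errors. This gives $|Z^\eps(\ff)-Z(\cP_r)|\lesssim r^c$. One more application shows that
\begin{equation}\label{eq:coarse}
|Z^\eps(\ff)-Z(\cP)|\le C(\Lambda)\,r^{c(\Lambda)}\quad\text{for every level $\cP$ at scale $r$.}
\end{equation}

For fixed $r$, the network $\cP_r$ has a fixed number of vertices. By \eqref{eq:green}, its covariance converges as $\eps\to0$ to a positive definite matrix that does not depend on $j$, once the same $C_*$ is used for the kernels being compared. Its sources converge as well. Letting $\eps\to0$ and then $r\to0$, we conclude that
\begin{equation}\label{eq:Zlim}
Z^*(\ff):=\lim_{\eps\to0}Z^\eps(\ff)\quad\text{exists and does not depend on $j$.}
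\end{equation}

\subsection{Small clusters}

\begin{lemma}\label{lem:small}
Let $U$ be a cube of side $r$, and let $r/\ell$ be a positive integer. Then
\begin{equation}\label{eq:dust}
\limsup_{\eps\to0}\E\sum_C\mu_C^\eps(U)^2e^{-2\ell^{-D}\mu_C^\eps(U)}\lesssim\ell^\sigma r^d .
\end{equation}
If $r\le1$ and $f\in C_c^+$, then
\begin{equation}\label{eq:light}
\limsup_{\eps\to0}\E\sum_C\mu_C^\eps(f)\mu_C^\eps(U)e^{-2\ell^{-D}\mu_C^\eps(U)}\lesssim r^d\big(r^c+(\ell/r)^{\sigma/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Split $U$ into cubes $b$ of side $\ell$. Lemmas \ref{lem:seed} and \ref{lem:screen} apply in lattice units, with $V=V_0$ a set of sites. In the present units $h_b=\ell^{-D}m\1_b$.

In the network $L_b$ without sources, select each cluster independently with probability $\tanh\mu_C(h_b)$. Let $\psi_b$ be equal to $s$ on the selected clusters and to zero elsewhere. The measure $\P^{L_b}_{h_b}$ has density $e^{-G_b(h_b,h_b)/2}\prod_C\cosh\mu_C(h_b)\gtrsim1$ with respect to this law. So the two upper bounds in \eqref{eq:seed} hold for $\psi_b$. The lower bound holds as well. Indeed, $Y=Y_{h_b}$ has mean of order $1$ and bounded second moment, so
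\[
\E\la\psi_b,h_b\ra=\E\sum_C\mu_C(h_b)\tanh\mu_C(h_b)\ge\E\frac Y{1+\sqrt Y}\gtrsim1 .
\]

Let $K\subset U$ be the union of the supports of independent copies of the $\psi_b$. Since $\tanh a\le1-e^{-2a}$, Lemma \ref{lem:mono} lets us couple $K$ inside the marked clusters of \eqref{eq:marks}, with $h=2\ell^{-D}m\1_U$. We do this in a large box and let the box grow. The expectations in \eqref{eq:dust} and \eqref{eq:light} are then at most $\E\,G^K(m\1_U,m\1_U)$ and $\E\,G^K(fm,m\1_U)$. Lemma \ref{lem:screen} now gives \eqref{eq:dust}.

For \eqref{eq:light}, let $H_A(x)$ be the probability that the lattice walk from $x$ hits $A$. Stopping the walk on $K$ gives
\[
G^K(fm,m\1_U)\le m(U)\operatorname{osc}_UG(fm)+\|G(fm)\|_\infty\,\la H_U-H_K,\,m\1_U\ra .
\]
The function $G(fm)$ converges locally uniformly to the H\"older continuous function $\cG f$. So the first term is $O(r^{d+c})$ in the limit. The function $H_U-H_K$ vanishes on $K$, and its energy is at most the capacity of $U$, which is $O(r^\nu)$. Subtract from $m\1_U$ the measure $\varrho$ of Lemma \ref{lem:screen} and use Cauchy--Schwarz. The mean of the second term is then at most $Cr^{\nu/2}(\ell^\sigma r^d)^{1/2}=Cr^d(\ell/r)^{\sigma/2}$.
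\end{proof}

Let $\varpi(x)=e^{-|x|}$. List the cluster measures as $\mu_1^\eps,\mu_2^\eps,\dots$, in decreasing order of $\mu^\eps_n(\varpi)$. By \eqref{eq:second}, $n\,\mu_n^\eps(\varpi)^2\le Y_{\varpi m}$, and the moments of $Y_{\varpi m}$ are bounded uniformly in $\eps$. So the sequence $(\mu_n^\eps)_n$ is tight for the product of the vague topologies. Together with \eqref{eq:dust}, the same bound gives, for every cube $U$,
\begin{equation}\label{eq:tail}
\lim_{M\to\infty}\limsup_{\eps\to0}\E\sum_{n>M}\mu_n^\eps(U)^2=0 .
\end{equation}

Let $(\mu_n)$ be any subsequential limit, with the zero measures discarded. By \eqref{eq:tail}, the point processes \eqref{eq:pp} converge along the subsequence. By \eqref{eq:tail}, \eqref{eq:Zbound} and the bound $|\log\Phi(a)|\lesssim|a|^2$,
\begin{equation}\label{eq:Zstar}
\E\prod_n\Phi\big(\mu_n(f_1),\dots,\mu_n(f_k)\big)=Z^*(\ff).
\end{equation}
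For $k=2$, formula \eqref{eq:two} shows that $\E\exp(\sum_n\xi_n\mu_n(f))=e^{\cG(f,f)/2}$ for every continuous $f$ with compact support. This is Item (2). In particular, $\E\sum_n\mu_n\otimes\mu_n$ has density $\cG$. So the measures $\mu_n$ have no atoms, and they almost surely vanish on any given Lebesgue null set.

\subsection{Identification of the limit}

By \eqref{eq:Zlim} and \eqref{eq:Zstar}, Item (1) follows from the next lemma. Its moment condition holds for subsequential limits, by \eqref{eq:second} and Fatou's lemma.

\begin{lemma}\label{lem:ident}
Let $(\mu_n)$ be a random collection of measures on an open set $O\subset\R^d$. Suppose that $\sum_n\mu_n(g)^2$ has a finite exponential moment for each $g\in C_c^+$ supported in $O$. Then the expectations in \eqref{eq:Zstar}, over all $k$ and all $f_i\in C_c^+$ supported in $O$, determine the law of $(\mu_n)$.
\end{lemma}

\begin{proof}
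Fix $g_1,\dots,g_l$. For $B\subset\{1,\dots,l\}$ with $|B|\ge2$, set $P_B=\sum_n\prod_{i\in B}\mu_n(g_i)$. Given a partition $\rho$ of $\{1,\dots,l\}$, take one source $\sum_{i\in A}t_ig_i$ for each block $A$ of $\rho$. Since $|\Phi(a)|\le e^{C|a|^2}$ for complex $a$, the expectation is analytic near $t=0$. Its coefficient of $t_1\cdots t_l$ is
\begin{equation}\label{eq:coef}
\sum_\pi\Big(\prod_{B\in\pi}c_B(\rho)\Big)\,\E\prod_{B\in\pi}P_B .
\end{equation}
Here $\pi$ ranges over the partitions without singletons, and $c_B(\rho)$ is the corresponding multilinear coefficient of $\log\Phi$. Write $\tau\le\rho$ if each block of $\tau$ lies in a block of $\rho$. From \eqref{eq:Z},
\[
c_B(\rho)=\sum_{\tau\text{ partition of }B}(-1)^{|\tau|-1}(|\tau|-1)!\,2^{|B|-|\tau|}\,\1_{\tau\le\rho}.
\]
Thus $\prod_{B\in\pi}c_B(\rho)$ equals $2^{l-|\pi|}\1_{\pi\le\rho}$ plus a combination of functions $\1_{\tau\le\rho}$ with $\tau$ strictly finer than $\pi$. The functions $\rho\mapsto\1_{\tau\le\rho}$ are linearly independent. So \eqref{eq:coef}, as $\rho$ varies, determines each $\E\prod_{B\in\pi}P_B$. Allowing repetitions among the $g_i$, we obtain all mixed moments of all power sums of degree at least $2$.

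Put $g=\sum_ig_i$ and $Y=\sum_n\mu_n(g)^2$. For a monomial $W$ in the power sums, the moments determine $\E[We^{-uY}]$ for small $|u|$, and hence for all $u\ge0$ by analyticity. A power sum $P$ of degree $p$ is at most $Y^{p/2}$. So the variables $e^{-Y}$ and $Pe^{-Y}$ are bounded, and their joint law is determined by their moments. Finally, the power sums give the moments of the finite, compactly supported measure
\[
\sum_n\mu_n(g)^2\,\delta_{(\mu_n(g_1),\dots,\mu_n(g_l))}.
\]
They therefore determine the point process \eqref{eq:pp}.
\end{proof}

\section{Conformal invariance and dimension of the scaling limit}\label{sec:conf}

\subsection{Proof of Item (3)}

Fix a M\"obius map $T$, and let $f_1,\dots,f_k\in C_c^+$ be supported away from $T(\infty)$. By Lemma \ref{lem:ident} and the absence of atoms, it suffices to show that
\begin{equation}\label{eq:mob}
Z^*(\ff)=Z^*(T^*\ff).
\end{equation}
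We use the identity $|Tx-Ty|^2=|T'(x)||T'(y)||x-y|^2$. It implies that $\cG(T^*u,T^*u')=\cG(u,u')$.

For large $M$, let $\Omega=B(0,M)\setminus B(T(\infty),1/M)$, where the second ball is omitted if $T(\infty)=\infty$. For small dyadic $r$, let $\mathcal Q$ be the family of dyadic cubes of side $r$ that meet $\Omega$. Let $\cP$ be the level $\cP_r$, but with $v_Q=Ar^{-\nu}$ for a constant $A$. We define a second level $\widetilde\cP$. For each $Q\in\mathcal Q$ it has the cell $T^{-1}Q$, with weights proportional to $|T'|^D$ and with noise variance $v_Q/\lambda_Q^2$, where
\[
\lambda_Q=r^{-d}\int_{T^{-1}Q}|T'|^D .
\]
We complete $\widetilde\cP$ by the cubes of $\cP$ that are disjoint from these cells. The map $T$ has bounded distortion near $T^{-1}\Omega$. So for suitable $A$ and $\Lambda$ depending on $M$ and $T$, both families are levels when $r$ and $\eps/r$ are small. We use $\ff$ on $\cP$ and $T^*\ff$ on $\widetilde\cP$.

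Next, pass to the traces on the cells indexed by $\mathcal Q$. In either level, the removed cells lie in a ball of radius $\delta_M$ away from the support of the sources, or outside $B(0,1/\delta_M)$, where $\delta_M\to0$ as $M\to\infty$. The chain started on that support hits the small ball with probability $O(\delta_M^\nu)$. To see this, apply optional stopping to the potential of the uniform measure on the sites of the ball. The function $GF$ is $O(1)$ on that ball and $O(\delta_M^\nu)$ outside $B(0,1/\delta_M)$. By Lemma \ref{lem:cont}(2), taking the traces changes the two values of $Z$ by $O(\delta_M^{\nu/2})$. For small $r$, the constant here does not depend on $M$.

Now let $\eps\to0$. By the invariance of $\cG$, the limiting field of the second trace has the law of $(\phi_Q/\lambda_Q)_{Q\in\mathcal Q}$, where $(\phi_Q)$ is the limiting field of the first. Moreover,
\[
\lambda_Q\int_Qf_i=(1+O(r))\int_{T^{-1}Q}T^*f_i .
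\]
By Lemma \ref{lem:cont}(1), the two limiting values of $Z$ differ by $O(r)$ for fixed $M$. We combine these bounds with \eqref{eq:coarse}, let $r\to0$, and then let $M\to\infty$. This proves \eqref{eq:mob}. \qed

\subsection{Proof of Item (4)}

For a cube $U$ of side $r$ and an integer $p\ge1$, Item (2) gives $\E\sum_n\mu_n(U)^{2p}\le C(p)\,r^{2pD}$. Fix $\eta>0$ and a bounded region, and take $p$ large. By the Borel--Cantelli lemma, almost surely $\mu_n(U)\le r^{D-\eta}$ for all $n$ and all small dyadic cubes $U$ in that region. So the lower local dimension is at least $D$.

For the converse, fix $f\in C_c^+$ and a dyadic $r$, and take a dyadic $\ell\asymp r^{1+\eta}$. Pass to the limit in \eqref{eq:light} by Fatou's lemma, and sum over the dyadic cubes $U$ of side $r$ in the region. We get
\[
\E\sum_n\mu_n(f)\sum_U\mu_n(U)\1_{\mu_n(U)\le\ell^D}\lesssim r^c+r^{\eta\sigma/2}.
\]
This is summable over dyadic $r$. Hence the following holds almost surely, for every $n$ with $\mu_n(f)>0$ and $\mu_n$-almost every $x$ in the region: for all small $r$, the dyadic cube of side $r$ containing $x$ has $\mu_n$-mass at least $cr^{D(1+\eta)}$. Countably many choices of $f$, $\eta$ and the region complete the proof of Theorem \ref{thm:main}. \qed

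\subsection{Proof of Corollary \ref{cor:three}}

The integral of $f_1\otimes\dots\otimes f_k$ against the measure in the corollary is $\E\sum_C\prod_i\mu_C^\eps(f_i)$. By \eqref{eq:tail} and the moment bounds, it converges to the integral against $\Gamma_k=\E\sum_n\mu_n^{\otimes k}$. This measure is M\"obius covariant by Item (3).

The measure $\Gamma_3$ is nonzero by Item (2). It gives no mass to the diagonals, since the $\mu_n$ have no atoms. By covariance, $(|x-y||y-z||z-x|)^{-D}\,\Gamma_3$ is a M\"obius invariant Radon measure on the space of triples of distinct points of $\R^d\cup\{\infty\}$. The M\"obius group acts transitively on this space, so such a measure is unique up to a constant factor. It is therefore a multiple of $(|x-y||y-z||z-x|)^{-d}\,dx\,dy\,dz$. Since $d-D=\nu/2$, the corollary follows. \qed

\end{document}
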